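# Convergent Expansions and Polynomial-Time Evaluation of Linear Recurrences and Orthogonal Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convergent expansions are constructed for the solutions of analytic linear recurrences $y(n+1)=A(n)y(n)$, $0\le n<N$. They hold uniformly in the coefficients, with no assumptions on eigenvalue gaps or turning points. For rational $A$ they lead to an algorithm that computes $y(N)$ with backward error $2^{-p}$. Its expected running time is polynomial in $\log N$, in $p$, and in the order, degree and bit length of the recurrence. For fixed order the algorithm is deterministic. As a consequence, values and individual zeros of all orthogonal polynomials with rational recurrence coefficients, including those of Charlier, Laguerre and Jacobi, can be computed in time polynomial in the logarithm of the degree.

*2020 Mathematics Subject Classification:* 39A06, 33C45, 41A60, 65Q30, 68W30.

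*Keywords & Phrases:* linear recurrences, orthogonal polynomials, convergent expansions, turning points, two-point Taylor polynomials, bit complexity.

## 1. Introduction

A convergent expansion can deliver any accuracy, and an asymptotic expansion remains cheap when a parameter becomes large. López and Temme [17] found expansions with both properties for the Charlier, Laguerre and Jacobi polynomials, by inserting one-point and two-point Taylor series [16] in Cauchy integrals. Their method needs an integral representation, bounded parameters and a restricted range of the variable.

In this paper we obtain arbitrary accuracy at small cost for every recurrence
$$y(n+1)=A(n)\,y(n),\qquad 0\le n<N, \tag{1.1}$$
in which $A$ is a $d\times d$ matrix of rational functions. The coefficients may be large, they may depend on $N$, and turning points may coalesce in any way.

We first show that, away from a few points, the recurrence has exact solutions $G(z)e^{\Phi(z)}$, with $\Phi$ diagonal and with geometrically convergent Taylor series for $G$ and $\Phi$ (Theorem 4.2). We then compute $y(N)$ in expected time polynomial in the length of the whole input, with $N$ written in binary (Theorem 5.3). General algorithms so far need about $N$ bit operations, or about $\sqrt N$ arithmetic operations [4, 6]. We know of no published bound that is polynomial in $\log N$ and uniform in the coefficients, even for $d=2$. Our bound is polynomial in $d$ as well.

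The method rests on an estimate at two points. For a differential system, the singular vectors of the transfer matrix between two suitable complex points select all the Liouville–Green solutions at once. No clusters of eigenvalues have to be separated, and this keeps the bounds polynomial in $d$. A recurrence cannot be stepped in a complex direction, so we first embed it exactly in a differential system.

For a general recurrence the error is a backward error, as it is when (1.1) is run in floating-point arithmetic. For orthogonal polynomials we obtain true relative errors, and we also compute zeros and Gauss weights (Theorem 6.1). The last section contains further examples. The exponents in the bounds have not been optimized, and no claim of practical speed is made.

## 2. Two estimates for scalar equations

Throughout, $s\ge2$ bounds the size of the problem. We may take $s$ larger than any given absolute constant. A quantity is called *polynomial* if it is at most $s^C$, and
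$$x\lesssim y\quad\text{means}\quad x\le 2^{s^C}y .$$
Here $C$ is an absolute constant that may change from line to line. If a hypothesis contains such constants, those in the conclusion depend only on them.

Norms are Euclidean, and for a matrix $M\lesssim y$ refers to its norm. A product of polynomially many factors $\lesssim1$ is $\lesssim1$. So is a determinant of polynomial order with entries $\lesssim 1$.

We consider polynomials
$$P(z,\xi)=\prod_{j=1}^m(\xi-\xi_j(z))=\sum_{k=0}^m a_k(z)\xi^k,$$
where $m$ is polynomial and the roots are analytic, distinct at $z=0$, and satisfy
$$|\xi_j(0)|^{\pm1}\lesssim1,\qquad \left|\frac{\xi_j(z)}{\xi_j(0)}-1\right|\le\frac1{32m^3}. \tag{2.1}$$
We write $P_0=P(0,\cdot)$, $\partial=d/dz$ and $Jf=(f,f',\dots,f^{(m-1)})$.

**Proposition 2.1.** *Let (2.1) hold for $|z|\le1$. There is a number $\omega$, $|\omega|=1$, such that every solution of $\sum_k a_kf^{(k)}=0$ satisfies*
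$$|Jf(z)|\lesssim|Jf(\omega)|+|Jf(-\omega)|,\qquad |z|\le \frac1{32m}.$$

*Proof.* Put $\varepsilon=1/(8m)$ and $\xi_j=\xi_j(0)$. Each condition $|\Re(\omega\xi_j)|\ge4\varepsilon|\xi_j|$ excludes at most a fraction $4\varepsilon$ of the circle, so some $\omega$ satisfies all of them. After a rotation we have $\omega=1$.

Fix $|z_0|\le\varepsilon/4$, and let $\gamma$ be the broken line from $-1$ through $z_0$ to $1$. Its chords have slope at most $\varepsilon/2$ in modulus. Let $\tau$ be the two-point Taylor polynomial of degree less than $2m$ with $J\tau=Jf$ at $\pm1$. Its coefficients are $\lesssim|Jf(1)|+|Jf(-1)|$. Put $u=f-\tau$, $v=P_0(\partial)u$ and $\|v\|=\max_\gamma|v|$. For $z\in\gamma$ define, integrating along $\gamma$,
$$u_\xi(z)=\int_{-1}^z e^{\xi(z-t)}v(t)\,dt\quad(\Re\xi<0),\qquad u_\xi(z)=-\int_z^1e^{\xi(z-t)}v(t)\,dt\quad(\Re\xi>0).$$

The function $\prod_{i\ne j}(\partial-\xi_i)u$ vanishes at $\pm1$ and solves $g'-\xi_jg=v$. Hence it equals $u_{\xi_j}$. Let $\mathcal D$ be the union of the discs $|\xi-\xi_j|\le\varepsilon|\xi_j|$, which do not meet the imaginary axis. For any polynomial $q$ of degree less than $m$, Lagrange interpolation and the residue theorem give
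$$q(\partial)u(z)=\frac1{2\pi i}\int_{\partial\mathcal D}\frac{q(\xi)}{P_0(\xi)}\,u_\xi(z)\,d\xi .$$
On the $j$th disc we have $\Re(\xi(z-t))\le-2\varepsilon|\xi_j|\,|\Re(z-t)|$ in the range of integration. Therefore $|u_\xi|\le\|v\|/(\varepsilon|\xi_j|)$ there. The $j$th circle has length $2\pi\varepsilon|\xi_j|$, so
$$|q(\partial)u(z)|\le m\,\|v\|\max_{\partial\mathcal D}|q/P_0|. \tag{2.2}$$

Take $q=P(z,\cdot)-P_0$. By (2.1), $|q/P_0|\le(1+1/(4m^2))^m-1\le1/(2m)$ on $\partial\mathcal D$. Since $P(z,\partial)u=-P(z,\partial)\tau$, we obtain $\|v\|\le2\max_\gamma|P(z,\partial)\tau|$. Now apply (2.2) at $z_0$ with $q=\xi^k$, $k<m$, for which $|q/P_0|\lesssim1$ on $\partial\mathcal D$. $\square$

The next proposition shows that (2.1) holds locally except near a few points.

**Proposition 2.2.** *Let $m$ be polynomial, let $F_0,\dots,F_m$ be analytic and $\lesssim1$ in $|z|<3$, and let $\sum_kF_k(0)\xi^k=\xi^m-1$. There is a set $Z$ of polynomially many points with the following property. If $|c|\le1$ and $\rho=\min(1,\operatorname{dist}(c,Z))\ge2^{-s}$, then in a disc $|z-c|\le\rho/s^C$ we have $|F_m|\gtrsim1$, and the roots of $\sum_kF_k(z)\xi^k$ are analytic, distinct, and satisfy (2.1) with $c$ in place of $0$.*

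*Proof.* Let $F$ be the product of $F_0$, $F_m$ and the discriminant of the polynomial. All three factors are $\lesssim1$, and $|F(0)|\ge1$. By Jensen's formula $F$ has polynomially many zeros in $|z|<2$, counted with multiplicity. These form $Z$.

Divide $F$ by the Blaschke product of these zeros for the disc $|z|<2$. The quotient has no zeros, is $\lesssim1$, and has modulus at least $1$ at the origin. By Harnack's inequality its modulus is $\gtrsim1$ for $|z|\le3/2$. For $|z-c|\le\rho/2$ each Blaschke factor has modulus at least $\rho/7$, so $|F|\gtrsim1$ there.

In this disc, therefore, $|F_0|,|F_m|\gtrsim1$, the roots are analytic and distinct, and $|\xi_j|^{\pm1}\lesssim1$. The real part of $\log(\xi_j(z)/\xi_j(c))$ is thus polynomially bounded. The Borel–Carathéodory inequality gives (2.1) in a disc that is smaller by a polynomial factor. $\square$

## 3. Convergent expansions for differential systems

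Let $B$ be a $d\times d$ matrix, analytic in $|z|<4$, with $d\le s$ and $\|B\|\le2^s$. We consider
$$Y'=BY. \tag{3.1}$$
Numerical methods based on slowly varying phase functions are given in [1, 5, 12]. For systems, Hu and Bremer [12] pass to a scalar equation by a cyclic vector (see [20]). They assume distinct eigenvalues and observe a loss of accuracy as $d$ grows. We apply a cyclic vector instead to
$$X'=BX-XB, \tag{3.2}$$
whose solutions are $YX_0Y^{-1}$ with constant $X_0$. Slowly varying projectors that nearly solve (3.2) are familiar from adiabatic theory [18].

### 3.1. Construction of the expansion

Write (3.2) as $x'=\mathcal Bx$, where $x$ has $m=d^2$ entries. For a row vector $\ell_0(z)$ put $\ell_{k+1}=\ell_k'+\ell_k\mathcal B$. Then $f=\ell_0x$ has the derivatives $f^{(k)}=\ell_kx$.

For $k\le m$, the row $\ell_k$ equals $\ell_0^{(k)}$ plus a combination of lower derivatives of $\ell_0$. By Cauchy's estimates, the matrix coefficients of this combination are $\lesssim1$ in $|z|<3$. Solving a triangular system, we find a polynomial $\ell_0$ of degree at most $m$, with coefficients $\lesssim1$, such that
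$$E(0)=I,\qquad\ell_m(0)=\ell_0(0). \tag{3.3}$$
Here $E$ is the matrix with rows $\ell_0,\dots,\ell_{m-1}$. Put
$$F_m=\det E,\qquad (F_0,\dots,F_{m-1})=-\ell_m\operatorname{adj}E. \tag{3.4}$$
Then $\sum_kF_k\ell_k=0$, so $\sum_kF_kf^{(k)}=0$. Also $Jf=Ex$.

By (3.3), Proposition 2.2 applies. Let $Z$, $c$ and $\rho\ge2^{-s}$ be as there. In the disc of that proposition we have $E^{\pm1}\lesssim1$. We rescale this disc, whose radius is $\gtrsim1$, to the unit disc and apply Proposition 2.1. This gives two points $z_\pm$ and a radius $\rho_1\ge\rho/s^C$ such that every solution of (3.2) satisfies
$$\|X(z)\|\lesssim\|X(z_-)\|+\|X(z_+)\|,\qquad|z-c|\le\rho_1. \tag{3.5}$$

**Theorem 3.1.** *There is an absolute constant $\kappa$ with the following property. For $B$ as above there is a set $Z$ of at most $s^\kappa$ points such that, in every disc $|z-c|<r$ with $|c|\le1$ and $r\le s^{-\kappa}\min(1,\operatorname{dist}(c,Z))$, equation (3.1) has a solution*
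$$Y=Ge^{\Phi},\qquad \|G\|,\ \|G^{-1}\|,\ \|\Phi\|\le2^{s^\kappa}, \tag{3.6}$$
*with $G$ and $\Phi$ analytic and $\Phi$ diagonal.*

*Proof.* If $\rho<2^{-s}$, take $\Phi=0$ and let $G$ be the solution with $G(c)=I$.

Otherwise let $U\Sigma V^*$ be the singular value decomposition of the transfer matrix of (3.1) from $z_-$ to $z_+$. Let $Y$ be the solution with $Y(z_-)=V$, so that $Y(z_+)=U\Sigma$. Denote the columns of $Y$ by $y_j$ and the rows of $Y^{-1}$ by $w_j$.

The matrix $y_jw_j$ solves (3.2), and at both $z_-$ and $z_+$ it is an orthogonal projector. By (3.5),
$$|y_j(z)|\,|w_j(z)|\lesssim1,\qquad|z-c|\le\rho_1 .$$
Let $\phi_j$ be analytic in this disc, with $\Re\phi_j$ equal to the Poisson integral of the boundary values of $\log|y_j|$. Both $\log|y_j|-\Re\phi_j$ and $\log|w_j|+\Re\phi_j$ are subharmonic. The maximum principle gives $|y_je^{-\phi_j}|\le1$ and $|w_je^{\phi_j}|\lesssim1$.

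With $\Phi=\operatorname{diag}(\phi_j)$ and $G=Ye^{-\Phi}$ we thus have $G^{\pm1}\lesssim1$. Multiplying $Y$ on the right by a constant diagonal matrix, we make $\Phi(c)=0$ without changing $G$. Finally, $\Phi'=G^{-1}(BG-G')\lesssim1$ for $|z-c|\le\rho_1/2$. $\square$

## 4. Convergent expansions for difference systems

We turn to
$$Y(z+1)=A(z)Y(z). \tag{4.1}$$
For a fixed equation the behaviour at infinity is described in [3]. Liouville–Green theory with a large parameter is given in [7], and turning points of second order equations are treated in [8, 10, 22]. These results concern prescribed configurations of the eigenvalues.

The construction of solutions from a boundary problem on a vertical line goes back to Birkhoff [2]; see Krichever [15] for the formulation in a strip. We need a version with bounds that remain valid far from that line.

### 4.1. Embedding in a differential system

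Let $K(z)$ be the companion matrix of a polynomial $P(z,\xi)$ as in Section 2, with $m=d$. It has ones above the diagonal and last row $-(a_0,\dots,a_{d-1})$. The unit column vectors are denoted by $\mathbf e_k$.

**Proposition 4.1.** *Let (2.1) hold for $|z|\le4T$. For a suitable $C$, if $T\ge s^C$, then $U(z+1)=K(z)U(z)$ has an invertible analytic solution in $|z|\le T/s^C$ with $U'U^{-1}\lesssim1$.*

*Proof.* Multiplying $U$ by $e^{i\theta z}\operatorname{diag}(e^{ik\theta})$ preserves the companion form and rotates the roots through $\theta$. So we may assume that $|\arg\xi_j(0)|\le\pi-2\varepsilon$, where now $\varepsilon=1/d$.

Put $\xi=-e^\omega$ with $|\Im\omega|\le\varepsilon$. Then $|\xi-\xi_j(0)|\ge\frac\varepsilon2\max(|\xi|,|\xi_j(0)|)$. With $K_0=K(0)$ it follows that
$$S(\omega):=(e^\omega+K_0)^{-1}\lesssim\frac1{1+|\xi|},\qquad\left|\frac{P(z,\xi)}{P_0(\xi)}-1\right|\le\frac14 . \tag{4.2}$$

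*Step 1: solutions attached to a point $w$, $|w|\le T$.* Let $\mathcal H=L^2(\mathbb R,\cosh(2\varepsilon y)\,dy)$, with scalar or matrix values, and write $g(y)=\int\hat g(\omega)e^{i\omega y}d\omega$. A Fourier multiplier that is analytic and bounded for $|\Im\omega|\le\varepsilon$ acts on $\mathcal H$ with norm at most its supremum. For $g\in\mathcal H$ put
$$H(\zeta)=\int_{\mathbb R}e^{\omega\zeta}S(\omega)\hat g(\omega)\,d\omega,\qquad0<\Re\zeta<1 .$$
This function is analytic. By (4.2), the map $x\mapsto H(x+i\,\cdot)$ extends continuously from $[0,1]$ to $\mathcal H$, with norm $\lesssim\|g\|$. Moreover $H(1+iy)+K_0H(iy)=g(y)$.

Let $\tilde K(y)=K(w-\frac12+iy)$ for $|y|\le T$, and $\tilde K(y)=K_0$ otherwise. Then $\tilde K-K_0=\mathbf e_db(y)$ with a row vector $b$, and
$$H(1+iy)+\tilde K(y)H(iy)=(I+\mathbf e_d\,bS)g .$$
To invert this operator, expand $P(w-\frac12+t,\xi)-P_0(\xi)=\sum_kt^kp_k(\xi)$. By (4.2) and Cauchy's estimates, $|p_k/P_0|\le\frac14(2T)^{-k}$. Since $S\mathbf e_d=-(1,\xi,\dots,\xi^{d-1})^{\mathsf T}/P_0(\xi)$, we have the identity of scalar operators
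$$bS\mathbf e_d=\sum_{k\ge0}\mathbf 1_{|y|\le T}\,(iy)^k\,\frac{p_k}{P_0}, \tag{4.3}$$
in which $p_k/P_0$ acts as a Fourier multiplier. This operator has norm at most $1/2$. Hence $I+\mathbf e_d\,bS$ has the inverse $I-\mathbf e_d(1+bS\mathbf e_d)^{-1}bS$, which is $\lesssim1$.

Choose $g$ such that $H(1+iy)+\tilde KH(iy)=\pi(\tilde K-I)/\cosh\pi y$. The right-hand side is $\lesssim1$ in $\mathcal H$. Define
$$U_w(z)=I+\frac{\sin\pi(z-w)}{\pi}\,H\bigl(z-w+\tfrac12\bigr),\qquad|\Re(z-w)|<\tfrac12 .$$
Then $U_w(w)=I$, and the boundary values satisfy $U_w(z+1)=K(z)U_w(z)$ for $z=w-\frac12+iy$, $|y|<T$. By Morera's theorem, this equation continues $U_w$ analytically to the square $|\Re(z-w)|,|\Im(z-w)|<T$.

Choose a polynomial $M\ge\pi$ with $\|K^{\pm1}\|\le e^M$. The bounds in $\mathcal H$ and the mean value inequality give
$$U_w(z)\lesssim\exp\bigl(M|\Re(z-w)|+(\pi-\varepsilon)|\Im(z-w)|\bigr) \tag{4.4}$$
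for $|\Re(z-w)|,|\Im(z-w)|\le T-1$.

There is also a solution $V_w$ of $V(z+1)K(z)=V(z)$ with $V_w(w)=I$ and the bound (4.4). Indeed, $V(2w-z)^{\mathsf T}$ has to solve the same boundary problem with $K_0^{\mathsf T}$ and $\tilde K(-y)^{\mathsf T}$. The scalar operator that occurs is (4.3), with $y$ replaced by $-y$ and the factors of each term in reverse order. Its norm is again at most $1/2$.

*Step 2: comparison.* Put $U=U_0$. For $|w|\le T/4$ the product $\Omega_w=V_wU$ has period $1$. On the lines $\Im(z-w)=\pm T/2$ it is $\lesssim e^{2M|w|+(\pi-\varepsilon)T}$, by (4.4). So its Fourier coefficient at $e^{2\pi ik(z-w)}$ is $\lesssim e^{2M|w|+(\pi-\varepsilon)T-\pi|k|T}$. Summing over $k\ne0$ gives
$$\Omega_w'(z)\lesssim e^{2M|w|+2\pi|z-w|-\varepsilon T},\qquad|z-w|\le T/4 . \tag{4.5}$$

Let $T_1=\varepsilon T/(8M)$. We have $\Omega_0(0)=I$. If $T\ge s^C$ with $C$ large, then (4.5) gives $\|\Omega_0(z)-I\|\le1/2$ for $|z|\le T_1$. In that disc $U$ is invertible, and $U^{-1}=\Omega_0^{-1}V_0\lesssim e^{2M|z|}$. For $|w|\le T_1$,
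$$U'(w)U(w)^{-1}=-V_w'(w)+\Omega_w'(w)U(w)^{-1}.$$
The first term is $\lesssim1$ by (4.4) and Cauchy's estimate. The second is $\lesssim e^{4M|w|-\varepsilon T}\le1$. $\square$

### 4.2. Construction of the expansion

**Theorem 4.2.** *There is an absolute constant $\kappa$ with the following property. Let $d\le s$ and $d\le R\le2^s$. Let $A$ be a $d\times d$ matrix, analytic in $|z|<4R$, with $\|A\|\le2^s$ and $|\det A(k)|\ge2^{-s}$ for $k=0,\dots,d-1$. Then there is a set $Z$ of at most $s^\kappa$ points such that (4.1) has a solution of the form (3.6) in every disc $|z-c|<r$ with*
$$|c|\le R,\qquad 2\le r\le s^{-\kappa}\min(R,\operatorname{dist}(c,Z)).$$

*Proof.* Put $\ell_k(z)=\ell_0(z+k)A(z+k-1)\cdots A(z)$ for $k\le d$. The matrices $A(0),\dots,A(d-1)$ have inverses $\lesssim1$. By Lagrange interpolation at $0,\dots,d$ we can therefore choose a polynomial $\ell_0$, with coefficients $\lesssim1$, such that (3.3) holds with $m=d$.

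Define $F_k$ by (3.4). These functions are $\lesssim1$ in $|z|<3R$. If $K$ is the companion matrix of $\sum_k(F_k/F_d)\xi^k$, then
$$E(z+1)A(z)=K(z)E(z).$$

Apply Proposition 2.2 in the variable $z/R$. It gives a set $Z_0$ in the $z$-plane, and we put $\rho(c)=\min(R,\operatorname{dist}(c,Z_0))$. Let $|c|\le R$ and let $\rho(c)$ exceed a suitable power of $s$. Then Proposition 4.1 gives an invertible solution $Y=E^{-1}U$ of (4.1) with $Y'Y^{-1}\lesssim1$ in $|z-c|<4t(c)$, where $t(c)=\rho(c)/s^C$.

Among these points $c$, those with $2^j\le\rho(c)<2^{j+1}$ lie in $|Z_0|+1$ discs of radius $2^{j+1}$. There are at most $s+1$ values of $j$. Hence we can select polynomially many of them, $c_i$, such that each such $c$ satisfies $|c-c_i|\le t(c_i)$ and $\rho(c_i)\ge\rho(c)/2$ for some $i$.

For each $i$ apply Theorem 3.1 to $B=t(c_i)Y'Y^{-1}$ in the variable $(z-c_i)/t(c_i)$, with a fixed power of $s$ in place of $s$. Let $Z$ consist of $Z_0$ and all the exceptional sets so obtained.

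If $\kappa$ is large enough, the condition $r\ge2$ forces $\rho(c)$ above the required power of $s$. The disc $|z-c|<r$ is then one of those covered by Theorem 3.1 for some $i$. The solution $Ge^\Phi$ differs from $Y$ by a constant right factor, so it satisfies (4.1). $\square$

**Remark 4.3.** For $|z-c|\le r/2$, the Taylor series of $G$ and $\Phi$ have remainders at most $2^{s^\kappa+1-k}$ after $k$ terms. Polynomially many such discs cover $[0,R]$, apart from polynomially many unit steps; the count is made in Section 5.1. Thus the number of expansions is polynomial in $d$, $\log R$ and $\log\|A\|$, provided the determinants in the hypothesis are not too small. The number of terms needed for $p$ correct bits exceeds $p$ by such a polynomial.

## 5. Approximation of recurrences in terms of Gamma functions

In (1.1) let $A=A_1/D$. The scalar $D$ and the entries of $A_1$ are polynomials with Gaussian integer coefficients, and $D(n)\ne0$ for $0\le n<N$. The required accuracy is $2^{-p}$. Let the integer $s$ bound $d$, $p$, $\log_2N$, the degrees, and the bit lengths of the coefficients. Time is counted in bit operations.

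For a fixed recurrence, evaluation at large indices is studied by van der Hoeven [11]. Here the recurrence is part of the input. The algorithm does not repeat the constructions of Sections 2–4, which serve only to bound its running time. It looks for a solution of
$$\mathcal LX:=X(z+1)A(z)-A(z)X(z)=0$$
with distinct eigenvalues. Splitting a system by such a solution is the eigenring method of computer algebra [20]. We use approximate polynomial solutions, in the spirit of Levin's method for oscillatory integrals [14].

### 5.1. Construction of the intervals

Until Theorem 5.2 we write $A$ for $A_1+2^{-p-1}I$, and we put $R=2^s$. The number $\det(2^{p+1}A_1(n)+I)$ is a Gaussian integer congruent to $1$ modulo $2$. Hence $A(n)^{-1}\lesssim1$ at all integers $0\le n\le R$.

Theorem 4.2 therefore applies, with a fixed power of $s$ in place of $s$. There are a set $Z$ of polynomial size and a constant $\kappa_1$ such that a solution $Ge^\Phi$ with $G^{\pm1}\lesssim1$ exists in $|z-a|<8L$ whenever
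$$8L\le s^{-\kappa_1}\min(R,\operatorname{dist}(a,Z)).$$
A dyadic interval $[a,a+L]\subset[0,R]$ that satisfies this inequality is called *good*. Both halves of a good interval are good. At most $8s^{\kappa_1}+|Z|(16s^{\kappa_1}+1)$ dyadic intervals of each length are not good.

On a dyadic interval we write matrix polynomials in the variable $x=(z-a)/L$. Let $\|\cdot\|_2$ be the Euclidean norm of the list of coefficients. We restrict $\mathcal L$ to polynomials of degree at most $q=s^{C_2}$ and put $Q=(I+4^q\mathcal L^*\mathcal L)^{-1}$. By the spectral theorem,
$$\|QX\|_2\le\|X\|_2,\qquad\|\mathcal LQX\|_2\le2^{-q}\|X\|_2,\qquad\|X-QX\|_2\le2^q\|\mathcal LX\|_2 . \tag{5.1}$$

Starting with $[0,R]$, each interval of length $L\ge2$ is treated as follows.

(i) Draw a constant matrix $W$ with independent entries uniform in $\{1,\dots,\nu\}$, where $\nu$ is the least power of $2$ with $\nu\ge4d^4$.

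(ii) Compute $X=QW$ in exact arithmetic.

(iii) Accept the interval if the characteristic polynomial of $X(a)$ has a discriminant of modulus at least $2^{-s^{C_1}}$. Otherwise bisect the interval.

The constant $C_1$ is fixed first and $C_2$ afterwards. We take $s$ so large that $q\le2^s$. The constants implied by $\lesssim$ in Sections 5.1 and 5.2 then do not depend on $C_2$.

**Proposition 5.1.** *There is a constant $C_1$ such that, for all sufficiently large $C_2$, a good interval is accepted with probability at least $3/4$.*

*Proof.* The matrix $X_*=G\operatorname{diag}(1,\dots,d)G^{-1}$ satisfies $\mathcal LX_*=0$ and is $\lesssim1$ for $|x|<8$. Its Taylor polynomial $X_q$ of degree $q$ differs from it by $\lesssim4^{-q}$ for $|x|\le2$. By Parseval's formula, $\|X_q\|_2\lesssim1$ and $\|\mathcal LX_q\|_2\lesssim4^{-q}$. So (5.1) gives
$$(QX_q)(a)-X_*(a)\lesssim2^{-q}.$$

Let $\Theta$ be the map $X\mapsto(Q^{1/2}X)(a)$. The adjoint of evaluation at $a$ is the inclusion of the constants, so $(QW)(a)=\Theta\Theta^*W$. Put $u=Q^{1/2}X_q$, so that $\Theta u=(QX_q)(a)$. For $\eta>0$ let $W_*=(\Theta\Theta^*+\eta^2)^{-1}\Theta u$. Then
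$$\|W_*\|_2\le\|u\|_2/\eta,\qquad\|\Theta\Theta^*W_*-\Theta u\|_2\le\eta\|u\|_2 .$$
The discriminant of $X_*(a)$ is at least $1$, and the discriminant has Lipschitz constant $\lesssim1$ on matrices $\lesssim1$. For a suitable $\eta\gtrsim1$ and large $C_2$, the polynomial $\Delta(W)=\operatorname{disc}(\Theta\Theta^*W)$ therefore has modulus at least $1/2$ at a point $W_*\lesssim1$. It has $d^2$ variables and degree less than $d^2$, so one of its coefficients has modulus $\gtrsim1$.

We finish with a quantitative form of the Schwartz–Zippel argument. Suppose that a polynomial in one variable, of degree less than $d^2$, has a coefficient of modulus $\gamma$. By Lagrange interpolation its modulus is at least $\gamma/(d^2(\nu+1)^{d^2})$ at all but at most $d^2$ points of $\{1,\dots,\nu\}$. Substituting the entries of $W$ one at a time, we get $|\Delta(W)|\gtrsim1$ with probability at least $1-d^4/\nu$. $\square$

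The expected number of tests in a good interval and its descendants is at most $\sum_k(2/4)^k=2$. So the expected total number of tests is polynomial. For fixed $d$ we can try all $\nu^{d^2}$ matrices $W$, and every good interval is then accepted.

### 5.2. Details on the coefficients

Consider any accepted interval, good or not. We write $\approx$ for equality up to an error $\lesssim2^{-q}$. At the integers $n$ of the interval, (5.1) gives $X(n)\lesssim1$ and
$$X(n+1)\approx A(n)X(n)A(n)^{-1}.$$
There are at most $2^s$ steps, so the characteristic polynomial of $X(n)$ is $\approx$ that of $X(a)$.

By (iii), the eigenvalues of $X(a)$ have mutual distances $\gtrsim1$. We compute approximations $x_1,\dots,x_d\in\mathbb Q(i)$ to them with error $2^{-q}$. Polynomial roots can be approximated in polynomial time [19]. By Rouché's theorem, $X(n)$ has simple eigenvalues $\approx x_j$. Let $\Pi_j(n)$ be its spectral projectors, and put
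$$E_j(z)=\prod_{i\ne j}\frac{X(z)-x_iI}{x_j-x_i}.$$
Then $E_j(n)\approx\Pi_j(n)\lesssim1$ and $E_j(n+1)A(n)\approx A(n)E_j(n)$.

Since $\operatorname{tr}\Pi_j(n)=1$, some diagonal entry of $E_j(n)$ exceeds $1/(2d)$ in modulus. Using Sturm sequences, we cut the interval at the floor and ceiling of each real zero of the nonzero polynomials $|E_j(t)_{ii}|^2-(2d)^{-2}$. This gives polynomially many pieces. On a piece of length greater than $1$ there is, for each $j$, an index $i=i(j)$ with $|E_j(n)_{ii}|\ge1/(2d)$ throughout. We define
$$g_j(z)=E_j(z)\mathbf e_i,\qquad\lambda_j(z)=\frac{(A(z)g_j(z))_i}{(g_j(z+1))_i}.$$
From now on $G=(g_1,\dots,g_d)$ and $\Lambda=\operatorname{diag}(\lambda_j)$.

We have $A(n)g_j(n)\approx\Pi_j(n+1)A(n)\mathbf e_i$. As $\Pi_j(n+1)$ has rank one, this vector is a multiple of $\Pi_j(n+1)\mathbf e_i\approx g_j(n+1)$. Comparing $i$th entries gives
$$A(n)g_j(n)\approx\lambda_j(n)g_j(n+1).$$
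The matrix with columns $\Pi_j\mathbf e_{i(j)}$ has an inverse with rows $\mathbf e_{i(j)}^{\mathsf T}\Pi_j/(\Pi_j)_{i(j)i(j)}$. Hence $G(n)^{\pm1}\lesssim1$, and
$$A(n)\approx G(n+1)\Lambda(n)G(n)^{-1}. \tag{5.2}$$
Because $A(n)^{\pm1}\lesssim1$, also $\Lambda(n)^{\pm1}\lesssim1$.

We now return to the original matrix $A=A_1/D$.

**Theorem 5.2.** *There is a randomized algorithm, always correct and with expected time polynomial in $s$, that divides $[0,N]$ into intervals with integer endpoints. For each interval $[a,b]$ of length greater than $1$ it produces a polynomial matrix $G$ and a diagonal rational matrix $\Lambda$ over $\mathbb Q(i)$ such that*
$$\|A(n)-G(n+1)\Lambda(n)G(n)^{-1}\|\le2^{-p},\qquad a\le n<b,$$
*and all these matrices $G$, $\Lambda$ and their inverses are $\lesssim1$ at the integers that occur. For fixed $d$ the algorithm can be made deterministic.*

*Proof.* Choose $C_2$ so large that the error in (5.2) is at most $2^{-p-1}$. Cut the partition at $N$ and divide $\Lambda$ by $D$, noting that $1\le|D(n)|\lesssim1$. Each test, and the work on each accepted interval, consists of linear algebra and root finding with data of polynomial size. The number of tests was bounded in Section 5.1. $\square$

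On each interval the approximating recurrence thus has the solutions $g_j(n)\prod_{a\le k<n}\lambda_j(k)$. These are polynomials multiplied by an exponential and a quotient of Gamma functions.

### 5.3. Details on the evaluation

A *floating-point vector* is a Gaussian integer vector multiplied by $2^e$, with the integer $e$ written in binary.

**Theorem 5.3.** *Let $y_0$ be a Gaussian integer vector with entries of at most $s$ bits. There is a randomized algorithm, always correct and with expected time polynomial in $s$, that computes a floating-point vector $y_N$ such that*
$$y_N=\tilde A(N-1)\cdots\tilde A(1)\tilde A(0)\,y_0$$
*for some matrices with $\|\tilde A(n)-A(n)\|\le2^{-p}$. For fixed $d$ the algorithm can be made deterministic.*

*Proof.* Apply Theorem 5.2 with $p+1$ in place of $p$. We first show that $\prod_{a\le n<b}\lambda_j(n)$ can be computed to any polynomial number of significant bits.

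It suffices to treat a polynomial $f$ of polynomial size, with Gaussian integer coefficients, that does not vanish at these integers. From $|f(n)|\ge1$ it follows that $|n-\zeta|\gtrsim1$ for each root $\zeta$. So we may replace the roots by approximations of polynomial length.

For a working precision $k$, split $\prod_n(n-\zeta)$ into the ranges $n\ge\Re\zeta+k$ and $n\le\Re\zeta-k$, and at most $2k+1$ remaining factors. Up to sign, each of the two ranges gives a quotient of Gamma functions whose arguments have real part at least $k$. Stirling's series gives their logarithms with absolute error $2^{-k}$ from $O(k)$ terms [21, Chap. 8].

On an interval $[a,b]$ of length greater than $1$, we compute $G(a)^{-1}y_a$ exactly and multiply its entries by these products. We then apply $G(b)$ and round to $k$ bits. Since $G(b)^{\pm1}\lesssim1$, the result differs from the exact image $y$ by a vector $\delta$ with $|\delta|\lesssim2^{-k}|y|$. On an interval of length $1$ we multiply by $A(a)$ and round.

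In both cases the computed vector is $(I+\delta y^*/|y|^2)y$, or zero if $y=0$. We absorb this factor into $\tilde A(b-1)$. For a sufficiently large polynomial $k$, it changes that matrix by at most $2^{-p-1}$. $\square$

## 6. Charlier, Laguerre, Jacobi and other orthogonal polynomials

Let $\pi_{-1}=0$, $\pi_0=1$ and
$$\pi_{k+1}(x)=(x-b_k)\pi_k(x)-a_k\pi_{k-1}(x),\qquad0\le k<n. \tag{6.1}$$
Here $a_k$ and $b_k$ are quotients of integer polynomials in $k$, with denominators that do not vanish in this range, and $a_k>0$ for $1\le k<n$.

For the Charlier polynomials $b_k=k+a$ and $a_k=ak$. For the monic Laguerre polynomials $b_k=2k+\alpha+1$ and $a_k=k(k+\alpha)$. With rational data, the Jacobi polynomials, the other families of the Askey scheme, and their associated polynomials are of the same form. Isolated exceptional coefficients, such as $b_0$ in the Jacobi case with $\alpha+\beta=0$, are inserted as single steps. Fast methods for the classical Gauss rules are given in [9], and a rigorous arbitrary-precision method for the Legendre case in [13].

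Let $x_1<\dots<x_n$ be the zeros of $\pi_n$, and let $w_1,\dots,w_n$ be the Gauss weights, normalized to have sum $1$. Let $s$ bound $p$, $\log_2n$, and the degrees and bit lengths of the data. The parameters may depend on $n$.

**Theorem 6.1.** *The following can be computed deterministically in time polynomial in $s$:*

(i) *$\pi_n(x)$ with relative error $2^{-p}$, for any given $x\in\mathbb Q(i)$ at distance at least $2^{-p}$ from the zeros;*

(ii) *$x_k$ with absolute error $2^{-p}$, for any given $k$;*

(iii) *$w_k$ with absolute error $2^{-p}$, if $x_k$ is at distance at least $2^{-p}$ from the other zeros.*

*Proof.* (i) Apply Theorem 5.3, with a higher precision $p'$, to the recurrence for $(\pi_k,\pi_{k-1})^{\mathsf T}$. Write
$$\tilde A(k)=\begin{pmatrix}\alpha_k&\beta_k\\ \gamma_k&\delta_k\end{pmatrix},$$
and let $(u_k,v_k)^{\mathsf T}$ be the perturbed solution. Put $\gamma_n=1$, $\delta_n=0$ and $v_{n+1}=u_n$. Then $v_0=0$, $v_1=\gamma_0$, and elimination of $u_k$ gives
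$$v_{k+2}=\Bigl(\frac{\gamma_{k+1}\alpha_k}{\gamma_k}+\delta_{k+1}\Bigr)v_{k+1}-\frac{\gamma_{k+1}}{\gamma_k}\det\tilde A(k)\;v_k,\qquad 0\le k<n.$$
The two coefficients differ from $x-b_k$ and $a_k$ by $\lesssim2^{-p'}$. Also $a_k\gtrsim1$ for $k\ge1$.

Let $\mathcal J$ be the symmetric Jacobi matrix with diagonal $b_k$ and off-diagonal $\sqrt{a_k}$, so that $\pi_n(x)=\det(x-\mathcal J)$. Then $u_n=\gamma_0\det(x-\mathcal J-\mathcal E)$ for a tridiagonal matrix $\mathcal E\lesssim2^{-p'}$. Hence
$$u_n/\pi_n(x)=\gamma_0\det\bigl(I-(x-\mathcal J)^{-1}\mathcal E\bigr).$$
We have $\|(x-\mathcal J)^{-1}\|\le2^p$ and $n\le2^s$. So this quotient differs from $1$ by $\lesssim2^{-p'}$, and a polynomial $p'$ suffices.

(ii) All zeros are $\lesssim1$. Put $\eta=2^{-p-2}$, $h=1/s$, $y_l=e^{lh}$, and
$$f(t)=\frac{2h}\pi\sum_{|l|\le L}\frac{t\,y_l}{t^2+y_l^2}=\operatorname{sign}(t)\,\frac h\pi\sum_{|l|\le L}\operatorname{sech}(lh-\log|t|).$$
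By Poisson summation, the sum over all $l\in\mathbb Z$ gives $\operatorname{sign}(t)(1+O(e^{-\pi^2/h}))$. So for a polynomial $L$ we have $|f|\le1+1/(4n)$ everywhere, and $|f(t)-\operatorname{sign}t|\le1/(4n)$ for $\eta\le|t|\lesssim1$. If $\mathcal N(t)$ counts the zeros not exceeding $t$, it follows that
$$\sigma(t):=\frac n2+\frac12\sum_jf(t-x_j)=\frac n2+\frac h\pi\sum_{|l|\le L}y_l\,\Re\,\frac{\pi_n'}{\pi_n}(t+iy_l)$$
lies between $\mathcal N(t-\eta)-\frac18$ and $\mathcal N(t+\eta)+\frac18$.

At a point $z=t+iy_l$ and for small $\tau$,
$$\frac{\pi_n(z+\tau)}{\pi_n(z)}=1+\tau\frac{\pi_n'}{\pi_n}(z)+O\bigl((n\tau/y_l)^2\bigr).$$
Therefore (i), with a higher polynomial precision, gives $\sigma(t)$ with error $1/8$. Comparing the result with $k-\frac12$ certifies either $x_k\le t+\eta$ or $x_k>t-\eta$. Bisection in $t$ finds $x_k$ in polynomially many steps.

(iii) Let $\pi^{(1)}_{n-1}$ be the associated polynomial, obtained by shifting $k$ to $k+1$ in the coefficients of (6.1). Then
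$$\pi^{(1)}_{n-1}(z)/\pi_n(z)=\sum_j\frac{w_j}{z-x_j}.$$
Find $x_k$ with error $\tau^2$ by (ii), and evaluate this quotient by (i) at the computed point plus $i\tau$. Multiplication by $i\tau$ gives $w_k+O(2^p\tau)$. Take $\tau=2^{-2p-C}$. $\square$

**Remark 6.2.** The expansions in [17] for $C_n^a(nx)$, $L_n^{(\alpha)}(nx)$ and $P_n^{(\alpha,\beta)}(x)$ exclude, respectively, $x=1$, the disc $|x|\le1$, and the endpoints $\pm1$. Theorem 6.1 has no such exceptional regions. Its cost remains polynomial in $\log n$ and $p$ when $x$ and the parameters have $(\log n)^{O(1)}$ bits. The usual normalizing factors are covered by Theorem 5.3 with $d=1$.

## 7. A few other examples

Suppose that the matrices $A(n)$ are unitary or column stochastic. Each factor then has norm $1$ in $\ell^2$ or in $\ell^1$. The forward error in Theorem 5.3, measured in that norm and relative to $y_0$, is at most $(1+\sqrt d\,2^{-p})^N-1$. Hence the distribution after $N$ steps of a Markov chain with $d$ states, whose transition probabilities are rational functions of time, can be computed to $p$ bits in expected time polynomial in $d$, $\log N$, $p$ and the size of the data. The same holds for unitary evolutions. No mixing or gap condition is needed.

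Differential equations are a special case. Let $y'=B(t)y$ on $[0,1]$, where $B$ is a polynomial matrix over $\mathbb Q(i)$ of size bounded by $s$. Apply Theorem 5.3 to $A(n)=I+hB(nh)$, with $N=1/h=2^{s^C}$ and accuracy $h^2$.

If $\Psi(t)$ is the propagator starting at $t=nh$, then $\tilde A(n)=\Psi(nh+h)(I+\Delta_n)$ with $\Delta_n\lesssim h^2$. The function $\Psi(t)(I+(t-nh)\Delta_n/h)$ solves a system with coefficient $B+\mathcal E$, where $\mathcal E\lesssim h$. So the output is the exact value at $t=1$ for an equation whose coefficient differs from $B$ by at most $2^{-p}$. In particular, a Schrödinger equation with a $d\times d$ Hamiltonian that is polynomial in $t$ can be solved to $p$ bits in expected time polynomial in $d$ and in the bit length of the Hamiltonian, whatever its level crossings.

Two questions remain. We do not know whether the random choice in Section 5.1 can be avoided when $d$ grows. We also make no claim about relative forward errors for arbitrary recurrences. Already for constant $A$, such a result would determine the sign of an entry of $A^N$ with $N$ given in binary, a problem studied in low dimensions in [23].

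## References

[1] F. J. Agocs and A. H. Barnett, An adaptive spectral method for oscillatory second-order linear ODEs with frequency-independent cost. arXiv:2212.06924.

[2] G. D. Birkhoff, The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations. *Proc. Amer. Acad. Arts Sci.* **49** (1913), 521–568.

[3] G. D. Birkhoff and W. J. Trjitzinsky, Analytic theory of singular difference equations. *Acta Math.* **60** (1933), 1–89.

[4] A. Bostan, P. Gaudry and É. Schost, Linear recurrences with polynomial coefficients and application to integer factorization and Cartier–Manin operator. *SIAM J. Comput.* **36** (2007), 1777–1806.

[5] J. Bremer, Phase function methods for second order linear ordinary differential equations with turning points. arXiv:2209.14561.

[6] D. V. Chudnovsky and G. V. Chudnovsky, Approximations and complex multiplication according to Ramanujan. In *Ramanujan Revisited*, Academic Press (1988), 375–472.

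[7] O. Costin and R. Costin, Rigorous WKB for finite-order linear recurrence relations with smooth coefficients. *SIAM J. Math. Anal.* **27** (1996), 110–134.

[8] A. Fedotov and F. Klopp, The complex WKB method for difference equations and Airy functions. arXiv:1810.04918.

[9] A. Gil, J. Segura and N. M. Temme, Fast and accurate computation of classical Gaussian quadratures. arXiv:2509.16716.

[10] J. S. Geronimo, O. Bruno and W. Van Assche, WKB and turning point theory for second-order difference equations. *Oper. Theory Adv. Appl.* **154** (2004), 101–138.

[11] J. van der Hoeven, Fuchsian holonomic sequences. *Appl. Algebra Engrg. Comm. Comput.* **36** (2025), 557–591.

[12] T. Hu and J. Bremer, A frequency-independent solver for systems of first order linear ordinary differential equations. arXiv:2309.13848.

[13] F. Johansson and M. Mezzarobba, Fast and rigorous arbitrary-precision computation of Gauss–Legendre quadrature nodes and weights. arXiv:1802.03948.

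[14] D. Levin, Procedures for computing one- and two-dimensional integrals of functions with rapid irregular oscillations. *Math. Comp.* **38** (1982), 531–538.

[15] I. M. Krichever, Analytic theory of difference equations with rational and elliptic coefficients and the Riemann–Hilbert problem. *Russian Math. Surveys* **59** (2004), 1117–1154.

[16] J. L. López and N. M. Temme, Two-point Taylor expansions of analytic functions. *Stud. Appl. Math.* **109** (2002), 297–311.

[17] J. L. López and N. M. Temme, Convergent asymptotic expansions of Charlier, Laguerre and Jacobi polynomials. *Proc. Roy. Soc. Edinburgh Sect. A* **134** (2004), 537–555.

[18] G. Nenciu, Linear adiabatic theory. Exponential estimates. *Comm. Math. Phys.* **152** (1993), 479–496.

[19] V. Y. Pan, Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. *J. Symbolic Comput.* **33** (2002), 701–733.

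[20] M. van der Put and M. F. Singer, *Galois Theory of Linear Differential Equations*. Springer, Berlin (2003).

[21] F. W. J. Olver, *Asymptotics and Special Functions*. Academic Press, New York (1974).

[22] Z. Wang and R. Wong, Asymptotic expansions for second-order linear difference equations with a turning point. *Numer. Math.* **94** (2003), 147–194.

[23] E. Galby, J. Ouaknine and J. Worrell, On matrix powering in low dimensions. *Proc. STACS 2015*, 329–340.
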